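\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bM}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nH}{\nabla_{\mathcal H}}
\newcommand{\DHo}{D_{\mathcal H}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}

\title{Integral Bochner formulas and Ricci lower bounds for
sub-Riemannian manifolds of arbitrary step}
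\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider complete equiregular sub-Riemannian manifolds of arbitrary step, with no assumption of symmetry. We suppose that a connection adapted to the grading has bounded torsion and horizontal Ricci curvature bounded from below, and that H\"ormander's condition holds in a quantitative form. We prove a ball-box theorem, volume doubling, the Poincar\'e and parabolic Harnack inequalities, Gaussian bounds for the heat kernel and its gradient, and the estimates of Cheng-Yau and Li-Yau. All of them are scale invariant, with constants depending only on the dimension and on the assumed bounds. No bound on the sectional curvature, on the injectivity radius, or on the covariant derivative of the full torsion is required. Theorems of Liouville and Bonnet-Myers type follow.
\end{abstract}

\tableofcontents

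\section{Introduction}

Let $\bM$ be a connected manifold and $\mathcal H\subset T\bM$ a bracket generating subbundle with an inner product. Minimizing the length of the curves tangent to $\mathcal H$ produces the Carnot-Carath\'eodory distance $d$, whose balls we denote by $B(x,r)$. The structure is \emph{equiregular of step $s$} if the brackets of length at most $j$ span a subbundle for each $j$, and $s$ is the first index for which this subbundle is $T\bM$. Once a measure $\mu$ is chosen, the horizontal gradient $\nH$ gives rise to a sub-Laplacian $L=\dv\nH$ and to a heat semigroup $P_t$ with kernel $p(x,y,t)$.

The local theory of these objects rests on the ball-box theorem of Nagel, Stein and Wainger \cite{NSW} and on Jerison's Poincar\'e inequality \cite{Je}; see \cite{BBP}, \cite{MM} for vector fields of limited smoothness. The constants in these results depend on norms of a frame in a chart. Riemannian geometry offers something of a different nature. There, by means of Bochner's identity
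\[
\tfrac12\Delta|\nabla f|^2-\la\nabla f,\nabla\Delta f\ra=|\nabla^2f|^2+\Ric(\nabla f,\nabla f),
\]
a one-sided bound on the Ricci tensor controls harmonic functions and the heat flow \cite{ChY}, \cite{LY}, although it controls neither charts, nor frames, nor the topology of small balls.

In \cite{BG1} Baudoin and Garofalo proposed to build such a theory for sub-Laplacians. Their tool was a generalized curvature-dimension inequality, which leads to Li-Yau, Harnack, Liouville and Myers theorems \cite{BG1}, \cite{BG2}, and also to doubling, Poincar\'e and distance comparison theorems \cite{BBG}, \cite{BBGM}. They singled out two restrictions of their method: the step (called rank in \cite{BG1}) is two, and the torsion of the connection is vertical, so that the vertical directions are symmetries.

Much work has gone into relaxing these restrictions. Hladky \cite{Hl} constructed connections and Bochner formulas for graded manifolds of any step. Baudoin and Wang \cite{BW} treated contact manifolds with torsion, and Grong and Thalmaier \cite{GT} Riemannian foliations. The closest work to ours is that of Baudoin and Yang \cite{BY}, who allow any step when the vertical bundle is integrable. From bounds on tensors which contain derivatives of the torsion, they obtain gradient bounds for $P_t$, stochastic completeness, eigenvalue estimates, and comparison theorems for the Riemannian distance. Li-Yau estimates with constants depending on the vector fields are in \cite{CaY}, \cite{CCL}, \cite{LYD}. As far as we know, in step three or more none of these works gives doubling, Poincar\'e, or scale invariant Harnack inequalities for the distance $d$ under a Ricci lower bound.

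\medskip

In this paper we remove both restrictions. We split $T\bM=V_1\oplus\dots\oplus V_s$, with $V_1=\mathcal H$, and we fix a complete Riemannian metric $g$ and \emph{any} metric connection $D$ preserving the layers $V_j$. Our assumption $RT(\kappa,R)$, stated in Definition \ref{D:RT}, says that at the scale $R$, and with the constant $\kappa$:
\begin{itemize}
\item the torsion of $D$ is bounded;
\item the Ricci tensor of $D$ is bounded from below on $\mathcal H$;
\item the brackets $V_1\otimes V_{k-1}\to V_k$ are uniformly onto, and this is detected by a tensor with bounded covariant derivative.
\end{itemize}
The definition also allows a variant of Yang-Mills type. We denote by $d_r$ the distance of the Riemannian metric $g_r=\sum_jr^{-2j}g|_{V_j}$.

\begin{theorem}\label{T:main}
Let $\bM$ have dimension $n$ and satisfy $RT(\kappa,R)$, where $0<R\le\infty$. There is $C=C(n,\kappa)$ such that the following hold for all $x,y\in\bM$ and all finite $0<r\le R$, $0<t\le R^2$.
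\begin{enumerate}
\item \textbf{Ball-box theorem:} $\ r\,d_r\le d\le Cr(1+d_r)$. In particular, if $R=1$, then $d\le C\max(d_g,d_g^{1/s})$.
\item \textbf{Doubling and Poincar\'e inequality:} $\ \mu(B(x,2r))\le C\mu(B(x,r))$, and for $f\in C^\infty(\bM)$
\[
\inf_{c\in\R}\int_{B(x,r)}|f-c|^2d\mu\le Cr^2\int_{B(x,r)}|\nH f|^2d\mu .
\]
\item \textbf{Harnack inequality and Gaussian bounds:} The parabolic Harnack inequality holds up to the scale $R$, one has $P_t1=1$, and
\[
\frac{e^{-Cd(x,y)^2/t}}{C\mu(B(x,\sqrt t))}\le p(x,y,t),\qquad
p(x,y,t)+\sqrt t\,|\nH p(\cdot,y,t)|(x)\le\frac{Ce^{-d(x,y)^2/Ct}}{\mu(B(x,\sqrt t))}.
\]
\item \textbf{Cheng-Yau type estimate:} If $u>0$ and $Lu=0$ in $B(x,r)$, then $|\nH\ln u|(x)\le C/r$.
\item \textbf{Li-Yau type inequality:} If $f\in C_0^\infty(\bM)$, $f\ge0$ and $f\not\equiv0$, then
\[
|\nH\ln P_tf|^2\le C\left(\frac{LP_tf}{P_tf}+\frac Ct\right).
\]
\item \textbf{Liouville type theorem:} If $R=\infty$, or if the Riemannian Ricci tensor of $g$ is nonnegative, then every positive solution of $Lu=0$ on $\bM$ is constant.
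\item \textbf{Myers and Lichnerowicz type theorem:} If $\Ric\ge\rho>0$ on $\mathcal H$ and $\rho R^2\ge C$, then $\bM$ is compact, $\pi_1(\bM)$ is finite, $\operatorname{diam}(\bM,d)\le C/\sqrt\rho$, and the first nonzero eigenvalue of $-L$ is at least $\rho/C$.
\end{enumerate}
\end{theorem}

Our hypotheses give no pointwise curvature-dimension inequality, and no lower bound for the Ricci tensor of $g_r$. The proof uses Bochner formulas in integral form instead, and it exploits two of their features. The first is that all the uncontrolled terms are divergences of bounded tensors. This is enough to obtain doubling and Poincar\'e inequalities for the unit balls of $g_r$, uniformly in $r$.

The second feature is triangularity: up to small errors, the formula for the layer $V_j$ involves only higher layers. We combine it with H\"ormander's condition to show that, when $R=1$, the functional
\[
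E(\e)=\min_u\int_\bM\Big(\sum_{j=1}^s\e^{2j-2}|\nabla_ju|^2+|f-u|^2\Big)d\mu
\]
satisfies the differential inequality
\[
\e E'(\e)\le C\e^{\gamma}E(\e),\qquad 0<\e\le1,
\]
with $\gamma>0$. Hence the Riemannian quantity $E(1)$ is bounded by the horizontal energy of $f$. This estimate is the center of the paper. It transfers the Riemannian information to the distance $d$, and it supplies the gain of regularity behind the pointwise gradient bounds.

Let us finally indicate what we do not prove. The structure is assumed equiregular. Our constants are not explicit, whereas those of \cite{BG1}, \cite{BG2} are. Theorem \ref{T:main} does not contain those papers in full, since they need no separate bound on the divergence of the torsion or on the brackets of vertical fields. The examples that we know of the last item have step at most two; in higher step, the first item converts any bound on the Riemannian diameter, such as that of \cite{BY}, into a bound for $d$. The passage from Harnack and gradient estimates to a Li-Yau inequality is not new, see \cite{LYD}. We include a short proof for completeness.

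\section{The framework and some examples}

\subsection{Preliminaries}

Throughout, $(\bM,g)$ is a smooth, connected, complete Riemannian manifold of dimension $n$, with distance $d_g$, balls $B_g(x,r)$, volume $\mu$, gradient $\nabla$ and Laplacian $\Delta$. Integrals are taken with respect to $\mu$. We are given an orthogonal splitting $T\bM=V_1\oplus\dots\oplus V_s$ such that $V_1\oplus\dots\oplus V_j$ is spanned by the brackets of length at most $j$ of sections of $\mathcal H=V_1$. We write $\pi_j$ for the projection onto $V_j$, and
\[
\nabla_j=\pi_j\nabla,\qquad\nH=\nabla_1,\qquad L=\dv\nH .
\]
Since $d\ge d_g$ and the two distances define the same topology, $(\bM,d)$ is a proper geodesic space.

A connection $D$ is \emph{adapted} if $g$ and all the $V_j$ are parallel. Such connections always exist; a canonical one is constructed in \cite{Hl}. We denote by
\[
T(X,Y)=D_XY-D_YX-[X,Y],\qquad\Rm(X,Y)=[D_X,D_Y]-D_{[X,Y]}
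\]
the torsion and the curvature, and we set $\Ric(Y,X)=\sum_a\la\Rm(e_a,Y)X,e_a\ra$. Here $(e_a)$ is an orthonormal frame made of sections of the layers. We write $a\in i$ when $e_a\in V_i$, and $D_a=D_{e_a}$. The symbol $D^{(i)}Y$ stands for the restriction of $DY$ to the directions in $V_i$, and $\DHo=D^{(1)}$.

For $X\in V_i$ and $Y\in V_j$, the component $\pi_kT(X,Y)$ is said to have \emph{degree} $i+j-k$. The components of negative degree vanish. Those of degree zero equal $-\pi_{i+j}[X,Y]$. They do not depend on $D$, and they form the \emph{symbol} $T_0$. We also set
\[
\theta_i(Y)=\sum_{a\in i}\la T(e_a,Y),e_a\ra,\qquad\theta=\theta_1+\dots+\theta_s .
\]
From $\dv Y=\sum_a\la[e_a,Y],e_a\ra$ we obtain the rule for integrating by parts:
\begin{equation}\label{div}
\dv Y=\sum_a\la D_aY,e_a\ra-\theta(Y).
\end{equation}

\subsection{The bounds on the Ricci tensor and on the torsion}

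\begin{definition}\label{D:RT}
Let $\kappa\ge1$ and $0<R\le\infty$, with the convention $\infty^0=1$. We say that $\bM$ satisfies $RT(\kappa,R)$ if there is an adapted connection with the following properties.
\begin{itemize}
\item[(i)] $|\pi_kT(X,Y)|\le\kappa R^{k-i-j}|X||Y|$ for $X\in V_i$, $Y\in V_j$ and $k\le i+j$.
\item[(ii)] $\Ric(X,X)\ge-\kappa R^{-2}|X|^2$ for $X\in\mathcal H$.
\item[(iii)] There are smooth tensors $J_k:V_1\otimes V_{k-1}\to V_k$, $2\le k\le s$, with $|J_k|\le\kappa$ and
\begin{equation}\label{hor}
\sum_{a\in1,\ b\in k-1}\la J_k(e_a,e_b),Z\ra\la T(e_a,e_b),Z\ra\ge\kappa^{-1}|Z|^2,\qquad Z\in V_k,
\end{equation}
and one of the following two alternatives holds:
\begin{itemize}
\item[(a)] for all $k$, $i$ and $X\in V_i$, $\ |D_XJ_k|\le\kappa R^{-i}|X|$;
\item[(b)] for all $k$, $\ \Ric\ge-\kappa R^{-2k}$ on $V_k$, and
\[
\Big|\sum_{a\in1}(D_aJ_k)(e_a,\cdot)\Big|\le\kappa R^{-1},\qquad
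\Big|\sum_{b\in k-1}(D_bJ_k)(\cdot,e_b)\Big|\le\kappa R^{1-k}.
\]
\end{itemize}
\end{itemize}
\end{definition}

The natural choice is $J_k=T_0$, for which \eqref{hor} is the uniform H\"ormander condition. The definition only asks that $T_0$ be positively correlated with a regular tensor.

\begin{example}
A complete Riemannian manifold with $\Ric\ge-R^{-2}$ satisfies $RT(1,R)$. A Carnot group satisfies $RT(\kappa,\infty)$ for some $\kappa$, with the connection for which the left-invariant fields are parallel. Every compact equiregular manifold satisfies $RT(\kappa,1)$ for some $\kappa$.
\end{example}

\begin{example}
When the sub-Riemannian symbol is constant, there is a canonical adapted connection with $DT_0=0$, see \cite{Mo}, \cite{Gro}. For any such connection (iii) is automatic, and the assumption reduces to \emph{bounded torsion and a lower bound on the horizontal Ricci curvature}. This applies to the Tanaka-Webster connection of a strictly pseudoconvex CR manifold, and to structures of any step with constant symbol.
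\end{example}

\begin{example}
In the setting of \cite{BG1} the vertical bundle has a parallel orthonormal frame, so that $\Ric=0$ on $V_2$. Alternative (b) holds with $J_2=T_0$ as soon as $T_0$ is bounded, uniformly onto, and has bounded divergence. This includes the Yang-Mills case, where the divergence is zero.
\end{example}

\begin{example}
Some regularity of $J_k$ is necessary. On $\R^4$ let the frame
\[
X_1=\partial_1+N^{-1}\cos(Nx_3)\partial_4,\quad X_2=\partial_2+N^{-1}\sin(Nx_3)\partial_4,\quad X_3=\partial_3,\quad Z=\partial_4
\]
be orthonormal and parallel, with $\mathcal H$ spanned by the $X_i$. The curvature vanishes, and (i), (ii), \eqref{hor} hold with $R=\infty$ and $J_2=T_0$, uniformly in $N$. Yet the points $0$ and $(0,0,0,1)$ have $d_g\le1$ and $d\ge N$.
\end{example}

\subsection{Dilations}\label{SS:dil}

The connection $D$ is adapted for each of the complete metrics $g_r$, and its Ricci tensor is the same for all of them. The volume of $g_r$ is a constant multiple of $\mu$, and
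\[
|\nabla f|^2_{g_r}=\sum_jr^{2j}|\nabla_jf|^2 .
\]
Passing from $g$ to $g_r$ changes $d$ into $d/r$ and $L$ into $r^2L$. It multiplies the norm of a torsion component of degree $m$ by $r^m$, and does not change that of $J_k$. Thus, if $g$ satisfies $RT(\kappa,R)$, then $g_r$ satisfies $RT(\kappa,R/r)$. In particular $g_r$ satisfies $RT(\kappa,1)$ for every $r\le R$.

The condition also passes to $\bM\times\R$, when the new direction is added to $\mathcal H$. From now on $C$ and $c$ denote positive constants depending only on $n$, $\kappa$ and on the parameters shown as subscripts.

\subsection{Consequences of doubling and of the Poincar\'e inequality}

We will use the following results of Grigor'yan \cite{Gri}, Saloff-Coste \cite{SC1}, \cite{SC2} and Sturm \cite{St}, both for $(d,\nH,L)$ and for $(d_g,\nabla,\Delta)$.

\begin{theorem}\label{T:known}
Suppose that for all $x\in\bM$, $r\le R$ and $f\in C^\infty(\bM)$
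\[
\mu(B(x,2r))\le C_1\mu(B(x,r)),\qquad\inf_c\int_{B(x,r)}|f-c|^2\le C_1r^2\int_{B(x,C_1r)}|\nH f|^2 .
\]
Then $P_t1=1$, and the following hold with constants depending only on $C_1$.
\begin{itemize}
\item[(1)] Both inequalities extend up to any fixed multiple of $R$, with constants depending also on this multiple, and the second holds with the same ball on both sides. If $R<\infty$, then $\mu(B(x,r))\le Ce^{Cr/R}\mu(B(x,R))$ for all $r$.
\item[(2)] There is $q>2$ such that, for $r\le R$ and $f$ compactly supported in $B=B(x,r)$,
\[
\Big(\frac1{\mu(B)}\int|f|^q\Big)^{2/q}\le\frac C{\mu(B)}\int\big(r^2|\nH f|^2+f^2\big).
\]
If $\bM$ is not compact, the term $f^2$ can be omitted.
\item[(3)] If $r\le R$ and $v\ge0$ solves $\partial_tv=Lv$ in $B(x,2r)\times(t-2r^2,t]$, then
\[
v+r^2|\partial_tv|\le Cv(x,t)\quad\text{on }B(x,r)\times[t-\tfrac32r^2,t-\tfrac12r^2].
\]
\item[(4)] For $t\le R^2$, the kernel $p$ satisfies the lower bound in item 3 of Theorem \ref{T:main}, and $p+t|\partial_tp|$ satisfies the upper bound.
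\end{itemize}
\end{theorem}

\section{The Ricci tensor of an adapted connection}

In this section and the next we assume $RT(\kappa,1/\e)$, with $0<\e\le1$. Then
\[
|T_0|\le C,\qquad T=T_0+O(\e),\qquad\theta_i=O(\e).
\]
We call a tensor \emph{$i$-negligible} if it has the form
\[
\sum_{a\in i}(D_aA)(e_a,\cdot)+A',\qquad|A|+|A'|\le C\e,
\]
and \emph{negligible} if it is a sum of such tensors for $i=1,\dots,s$. If $A=O(\e)$, every contraction of $DA$ is negligible, and it is $i$-negligible when the derivative is taken along $V_i$. By the Leibniz rule, negligible tensors remain negligible after contraction with a tensor $S$ such that $|S|+|DS|\le C$.

We denote by $\Ric_i$ the symmetric part of $\Ric(\pi_i\cdot,\pi_i\cdot)$. The two propositions below come from the first Bianchi identity, in which $\mathfrak S$ is the cyclic sum:
\begin{equation}\label{bianchi}
\mathfrak S\,\Rm(X,Y)Z=\mathfrak S\big[(D_XT)(Y,Z)+T(T(X,Y),Z)\big].
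\end{equation}

\begin{proposition}\label{P:mixed}
There is an $i$-negligible tensor $S_i$ such that, for $X\in V_i$ and $Y\in T\bM$,
\[
\Ric(Y,X)=\Ric_i(X,Y)-(D_Y\theta_i)(X)+S_i(X,Y).
\]
\end{proposition}

\begin{proof}
Apply \eqref{bianchi} to $(e_a,Y,X)$, take the inner product with $e_a$, and sum over $a\in i$. The curvature operators are skew-symmetric and preserve the layers. Hence the left-hand side is $\Ric(Y,X)-\Ric(X,\pi_iY)$. The terms quadratic in $T$ are $O(\e)$, because for $Y\in V_j$ their part quadratic in $T_0$ lies in $V_{2i+j}$, which is orthogonal to $V_i$. The other terms are
\[
\sum_{a\in i}\la(D_aT)(Y,X),e_a\ra-(D_Y\theta_i)(X)+(D_X\theta_i)(Y).
\]
Since $\pi_iT(\cdot,\pi_i\cdot)$ has positive degree, the first and the third are $i$-negligible. On $V_i\times V_i$ so is the second. Therefore the skew-symmetric part of $\Ric(\pi_i\cdot,\pi_i\cdot)$ is $i$-negligible, and $\Ric(X,\pi_iY)$ can be replaced by $\Ric_i(X,Y)$.
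\end{proof}

\begin{proposition}\label{P:vertical}
Under alternative (a), the tensor $\Ric_i$ is negligible for every $i\ge2$.
\end{proposition}

\begin{proof}
Let $Z,W\in V_i$. We show by induction on $k$ that the restriction of $\Rm(Z,W)$ to $V_k$ is negligible. For $X\in V_1$, project \eqref{bianchi}, written for $(Z,W,X)$, onto $V_1$. Only $\Rm(Z,W)X$ remains on the left, and the right-hand side is negligible because $\pi_1T=O(\e)$.

For $X\in V_1$ and $Y\in V_{k-1}$, the Ricci identity for $J_k$ reads
\begin{align*}
\Rm(Z,W)J_k(X,Y)={}&J_k(\Rm(Z,W)X,Y)+J_k(X,\Rm(Z,W)Y)\\
&+\big(D^2_{Z,W}J_k-D^2_{W,Z}J_k+D_{T(Z,W)}J_k\big)(X,Y).
\end{align*}
The right-hand side is negligible, by induction and because $DJ_k=O(\e)$. By \eqref{hor} we have $|J_k^*U|\ge c|U|$ for $U\in V_k$. So the right inverse $J_k^*(J_kJ_k^*)^{-1}$ of $J_k$ is bounded together with its covariant derivative. Composing with it completes the induction. The proposition follows by taking $k=i$ and a trace.
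\end{proof}

Set $\cR_i=\Ric_i+\kappa\e^{2i}\la\pi_i\cdot,\pi_i\cdot\ra$. We let $\cR=\cR_1$ under alternative (a), and $\cR=\sum_i\cR_i$ under alternative (b). In both cases
\begin{equation}\label{Rpos}
\cR\ge\cR_1\ge0,\qquad\text{and}\qquad\cR-\sum_i\Ric_i\ \text{ is negligible.}
\end{equation}
No upper bound on $\cR$ is available.

\section{Bochner formulas in integral form}

We write $f_{X,Y}=\la D_X\nabla f,Y\ra$, and we abbreviate $e_a$ to $a$ in this notation. One has
\begin{equation}\label{hess}
f_{X,Y}-f_{Y,X}=-df(T(X,Y)).
\end{equation}
To each layer we attach the operator
\[
\Delta_if=\sum_{a\in i}f_{a,a}-\theta_i(\nabla_if).
\]
Its first order term is chosen so as to absorb the derivative $D_Y\theta_i$ in Proposition \ref{P:mixed}. By \eqref{div},
\begin{equation}\label{drift}
\Big|\Delta f-\sum_i\Delta_if\Big|\le C\e|\nabla f|,\qquad\Delta_1f-Lf=(\theta-\theta_1)(\nH f).
\end{equation}
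For a vector, or a vector valued form, $W$ we set
\[
[W]_j=\e|W|+\sum_{k>j}|\pi_kW| .
\]

\begin{theorem}[Triangular Bochner formula]\label{T:bochner}
Let $Y$ be a compactly supported Lipschitz section of $V_j$, and let $f$ be smooth near its support. Then
\begin{multline*}
\Big|\int\la\nabla\Delta_if,Y\ra+\la D^{(i)}\nabla f,D^{(i)}Y\ra+\Ric_i(\nabla f,Y)\Big|\\
\le C\int[\nabla f]_j\big(|D^{(i)}Y|+|Y|\big)+[D^{(i)}\nabla f]_j\,|Y| .
\end{multline*}
\end{theorem}

\begin{proof}
All sums are over $a\in i$. Differentiating \eqref{hess} gives
\[
\sum\la D^2_{a,a}\nabla f,Y\ra=\sum\la D^2_{a,Y}\nabla f,e_a\ra-\sum\big(D_a(df\circ T)\big)(e_a,Y).
\]
Since $D^2_{a,Y}-D^2_{Y,a}=\Rm(e_a,Y)-D_{T(e_a,Y)}$, the first sum on the right equals
\[
Y\Big(\sum f_{a,a}\Big)+\Ric(Y,\nabla_if)-\sum f_{T(e_a,Y),a}.
\]
We insert Proposition \ref{P:mixed} and the identity
\[
(D_Y\theta_i)(\nabla_if)=Y(\theta_i(\nabla_if))-\sum\theta_i(e_a)f_{Y,a}.
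\]
The result is
\begin{align*}
\sum\la D^2_{a,a}\nabla f,Y\ra={}&\la\nabla\Delta_if,Y\ra+\Ric_i(\nabla f,Y)\\
&+\sum\theta_i(e_a)f_{Y,a}-\sum f_{T(e_a,Y),a}\\
&+S_i(\nabla_if,Y)-\sum\big(D_a(df\circ T)\big)(e_a,Y).
\end{align*}
We integrate this identity. By \eqref{div}, the left-hand side gives $-\int\la D^{(i)}\nabla f,D^{(i)}Y\ra$, up to an error $C\e\int|D^{(i)}\nabla f||Y|$.

The main observation is that $T(e_a,V_j)\subset V_{i+j}$ up to $O(\e)$. In the second line we use \eqref{hess} to bring the index $a$ into the first place. That line is then bounded by $C([D^{(i)}\nabla f]_j+[\nabla f]_j)|Y|$.

In the third line we integrate by parts along $V_i$. The term $S_i$ contributes at most
\[
C\e\int|\nabla f|\big(|D^{(i)}Y|+|Y|\big)+|D^{(i)}\nabla f||Y| .
\]
The last term contributes $\int\sum df(T(e_a,D_aY))$, up to $C\e\int|\nabla f||Y|$. As $D_aY\in V_j$, this integral is bounded by $C\int[\nabla f]_j|D^{(i)}Y|$.
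\end{proof}

\begin{corollary}
For $Y$ and $f$ as above,
\begin{equation}\label{Btri}
\Big|\int\la\nabla\Delta f,Y\ra+\la D\nabla f,DY\ra+\cR(\nabla f,Y)\Big|\le C\int[\nabla f]_j\big(|DY|+|Y|\big)+[D\nabla f]_j|Y| .
\end{equation}
For an arbitrary compactly supported Lipschitz vector field $Y$,
\begin{align}
\Big|\int\la\nabla\Delta f,Y\ra+\la D\nabla f,DY\ra+\cR(\nabla f,Y)\Big|&\le C\int|\nabla f|\big(|DY|+|Y|\big)+|D\nabla f||Y|,\label{Bfull}\\
\Big|\int\la\nabla\Delta_1f,Y\ra+\la\DHo\nabla f,\DHo Y\ra+\cR_1(\nabla f,Y)\Big|&\le C\int|\nabla f|\big(|\DHo Y|+|Y|\big)+|\DHo\nabla f||Y|.\label{Bhor}
\end{align}
\end{corollary}

\begin{proof}
To obtain \eqref{Btri}, sum over $i$ and use \eqref{Rpos} and \eqref{drift}, with one integration by parts for each of them. Summing over $j$ gives \eqref{Bfull}. For \eqref{Bhor}, take $i=1$ in the theorem and sum over $j$.
\end{proof}

Since $g$ is complete, $C_0^\infty(\bM)$ is a core for $\Delta$ in $L^2$. The choice $Y=\nabla f$ in \eqref{Bfull} thus gives
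\begin{equation}\label{CZ}
\int|D\nabla f|^2+\cR(\nabla f,\nabla f)\le C\big(\|\Delta f\|_2^2+\|\nabla f\|_2^2\big),\qquad f\in\operatorname{Dom}(\Delta).
\end{equation}

\section{Volume growth for the dilated metrics}

In this section we assume $RT(\kappa,1)$, and all the notions are Riemannian. By section \ref{SS:dil}, the results apply to every $g_r$ with $r\le R$.

Let $\varphi\ge0$ be Lipschitz with compact support, and write $w=|\nabla f|^2$, $h=|D\nabla f|$. Taking $Y=\varphi\nabla f$ in \eqref{Bfull}, and recalling \eqref{div}, we obtain with $\delta=1$
\begin{equation}\label{WB}
\begin{gathered}
\int\big(\la\nabla\Delta f,\nabla f\ra+\tfrac12h^2\big)\varphi+\tfrac12\la\nabla w,\nabla\varphi\ra\le C\delta\int w\,(\varphi+|\nabla\varphi|),\\
|\Delta f|\le C(h+\delta\sqrt w),\qquad|\nabla w|\le2h\sqrt w .
\end{gathered}
\end{equation}
By homogeneity, \eqref{WB} holds for the metric $\delta^{-2}g$ whenever $0<\delta\le1$.

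\subsection{A Riemannian gradient estimate}

The term $|\nabla\varphi|$ in \eqref{WB} prevents the use of the maximum principle. We will instead test against the heat kernel, and for this we need the following bound.

\begin{lemma}\label{L:kernel}
Let $k_t$ be the minimal heat kernel of $\delta^{-2}g$, with any fixed pole. Then
\[
\int_0^1\int|\nabla k_t|\,dt\le C .
\]
\end{lemma}

\begin{proof}
Let $0<t_0\le1$. Take a Lipschitz function $0\le\eta\le1$ with compact support in $\bM\times(0,4t_0)$, such that $|\nabla\eta|\le1$ and $|\partial_t\eta|\le2/t_0$. Set $\zeta=\eta^4$ and $f=\ln k_t$, so that $\partial_tf=\Delta f+w$. Then
\[
\frac d{dt}\int wk\zeta=\int2\la\nabla\Delta f,\nabla f\ra k\zeta+\la\nabla w,\nabla k\ra\zeta-w\la\nabla\zeta,\nabla k\ra+wk\,\partial_t\zeta .
\]
We apply \eqref{WB} with $\varphi=k\zeta$. The terms $\la\nabla w,\nabla k\ra\zeta$ cancel. Since $|\nabla k|=k\sqrt w$, integration in time and Young's inequality give
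\[
\iint h^2\eta^4k\le C\iint\big(w^{3/2}\eta^3+t_0^{-1}w\eta^2\big)k .
\]
On the other hand,
\[
I:=\iint w^2\eta^4k=-\iint k\,\dv(w\eta^4\nabla f)\le C\iint\big(wh\eta^4+w^{3/2}\eta^3\big)k .
\]
We combine the two estimates and use H\"older's inequality together with $\int k_t\le1$. This gives $I\le C(t_0^{1/4}I^{3/4}+t_0^{-1/2}I^{1/2})$, whence $I\le C/t_0$. By completeness we may let $\eta\to1$ on $\bM\times[t_0,2t_0]$, and we find
\[
\int_{t_0}^{2t_0}\int|\nabla k_t|\,dt\le(C/t_0)^{1/4}\,t_0^{3/4}\le C\sqrt{t_0}.
\]
It remains to sum over $t_0=2^{-m}$, $m\ge1$.
\end{proof}

\begin{proposition}\label{P:riemCY}
If $r\le1$, and $u>0$ satisfies $\Delta u=0$ in $B_g(x_0,2r)$, then $|\nabla\ln u|(x_0)\le C/r$.
\end{proposition}

\begin{proof}
Let $f=\ln u$. Let $A$ be the maximum of $(r-d_g(x_0,\cdot))|\nabla f|$ on the closed ball of radius $r$, attained at a point $x$. We must bound $A$, so we assume that it is large. We pass to the metric $\delta^{-2}g$, where $\delta=1/|\nabla f|(x)\le1/A$. In this metric
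\[
\Delta f=-w,\qquad w(x)=1,\qquad w\le(1-A^{-1/2})^{-2}\le4\quad\text{on the ball of radius $\sqrt A$ about $x$}.
\]
Let $0\le\chi\le1$ vanish outside this ball, with $\chi(x)=1$ and $|\nabla\chi|\le A^{-1/2}$. Let $k_t$ have its pole at $x$. For an integer $q\ge2$ we use $\varphi=w^{q-1}\chi^2k_t$ in \eqref{WB}. Since $h^2\ge cw^2-C\delta$, we obtain
\begin{multline*}
\int\Big(\frac{q-1}2w^{q-2}|\nabla w|^2-w^{q-\frac12}|\nabla w|+cw^{q+1}\Big)\chi^2k_t+\frac1{2q}\int\la\nabla w^q,\nabla(\chi^2k_t)\ra\\
\le C_q\,\delta\Big(1+\int|\nabla k_t|+\int w^{q-1}|\nabla w|\chi k_t\Big).
\end{multline*}
We fix $q=q(n,\kappa)$ so large that the first parenthesis is at least $w^{q-2}|\nabla w|^2+\frac c2w^{q+1}$.

Set $m(t)=\int w^q\chi^2k_t$. Then
\[
\int\la\nabla w^q,\nabla(\chi^2k_t)\ra=-m'(t)+\int k_t\la\nabla w^q,\nabla\chi^2\ra-w^q\la\nabla\chi^2,\nabla k_t\ra .
\]
The errors containing $\nabla w$ carry a factor $CA^{-1/2}$, and they are absorbed by the term $w^{q-2}|\nabla w|^2\chi^2k_t$. By H\"older's inequality we conclude that
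\[
m'(t)\ge c\,m(t)^{\frac{q+1}q}-CA^{-1/2}\Big(1+\int|\nabla k_t|\Big),\qquad m(0^+)=1 .
\]
Lemma \ref{L:kernel} first gives $m\ge1/2$ on $(0,1]$, and then $m(1)\ge1+c-CA^{-1/2}$. But $m(1)\le(1-A^{-1/2})^{-2q}$. Therefore $A\le C$.
\end{proof}

\subsection{Doubling and the Poincar\'e inequality}

Hebisch and Saloff-Coste \cite{HS} discovered that elliptic estimates on $\bM\times\R$ contain parabolic information on $\bM$. The next proof is a local form of their idea.

\begin{proposition}\label{P:riemPI}
The hypotheses of Theorem \ref{T:known} hold for $(d_g,\nabla,\Delta)$, with $R=1$ and $C_1=C(n,\kappa)$.
\end{proposition}

\begin{proof}
Let $r\le1$, $B=B_g(x,r)$, $2B=B_g(x,2r)$ and $\Omega=B_g(x,4r)$. Let $\ell=r/K$, where $K\ge1$ will be chosen below. Denote by $-\Lambda^2$ the Neumann Laplacian of $\Omega$, whose form domain is $W^{1,2}(\Omega)$. For $f\in L^2(\Omega)$ set
\[
U(\cdot,\sigma)=\frac{\cosh\sigma\Lambda}{\cosh\ell\Lambda}f\quad(|\sigma|\le\ell),\qquad Sf=U(\cdot,0).
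\]
These operators are the averages of the Neumann heat semigroup over the exit time from $(-\ell,\ell)$ of a one-dimensional Brownian motion started at $\sigma$. Hence they are symmetric, they preserve positivity, and they fix the constants. Moreover $U$ is harmonic in $\Omega\times(-\ell,\ell)$.

Take first $f=1_{\Omega\setminus B}$. Then $0\le U\le1$, and $U(\cdot,\sigma)\to0$ in $L^2(B)$ as $\sigma\to\pm\ell$. Successive odd reflections extend $U$ to a distributional, hence smooth, harmonic function on $B\times\R$ with $|U|\le1$. Proposition \ref{P:riemCY}, applied to $U+2$ on $\bM\times\R$, gives $|\partial_\sigma U(x,\cdot)|\le C/r$. Thus $Sf(x)\le C/K$. We fix $K$ so that
\[
S1_B(x)\ge\tfrac12 .
\]

For any $f\ge0$, the same proposition shows that the values of $Sf$ on $2B$ are comparable with each other. If $E\subset2B$ is measurable and $y\in2B$, the symmetry of $S$ therefore gives
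\[
\mu(B)\,S1_E(y)\ge c\int_BS1_E=c\int_ES1_B\ge c\,\mu(E).
\]
The choice $E=2B$ yields the doubling property. The inequality also says that $S(y,dz)\ge c\,\mu(dz)/\mu(B)$ on $B\times B$. Since $1-1/\cosh\lambda\le\lambda^2/2$, we obtain
\[
\frac c{\mu(B)}\int_B\int_B|f(y)-f(z)|^2\le\la f-Sf,f\ra_{L^2(\Omega)}\le\frac{\ell^2}2\int_\Omega|\nabla f|^2 .\qedhere
\]
\end{proof}

\section{A subelliptic inequality}

We now bring in H\"ormander's condition. In this section $\omega$ is a smooth positive weight, and $\|\cdot\|$ is the norm of $L^2(\omega\mu)$. The first lemma says that, at small scales, a function with small Laplacian has an almost horizontal gradient.

\begin{lemma}\label{L:vertical}
Assume $RT(\kappa,1/\e)$ with $\e\le1$, and $|\nabla\ln\omega|\le\lambda\e$. Let $u\in C^\infty(\bM)$ satisfy $\|\nabla u\|\le1$ and $\|\Delta u\|\le(1+\lambda)\e$. Then, for some $\gamma=\gamma(s)>0$,
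\[
\sum_{j\ge2}\|\nabla_ju\|^2\le C_\lambda\e^\gamma .
\]
\end{lemma}

\begin{proof}
The constants in this proof may depend on $\lambda$. Let $0\le\chi\le1$ be compactly supported Lipschitz functions with $\chi\to1$ and $\sup|\nabla\chi|\to0$. In \eqref{Btri} and \eqref{Bfull} we write the first term as $-\int\Delta u\,\dv Y$, and we recall that $|\dv Y|\le C(|DY|+|Y|)$.

With $Y=\chi^2\omega\nabla u$, inequality \eqref{Bfull} and $\cR\ge0$ give $\|\chi D\nabla u\|^2\le C(1+\|\chi D\nabla u\|)$. Hence $\|D\nabla u\|\le C$. This bound allows us to remove the cutoffs in the rest of the proof.

Set $a_j=\|\nabla_ju\|$ and $h_j=\|D\nabla_ju\|$. We take $Y=\chi^2\omega\nabla_ju$ in \eqref{Btri}. The term $\cR(\nabla u,Y)$ is nonnegative, because $\cR$ is block diagonal. We obtain
\begin{equation}\label{tri1}
h_j^2\le C\Big(\e+\sum_{k>j}(a_k+h_k)\Big).
\end{equation}

For $j\ge2$ let $\beta_{ab}=\la J_j(e_a,e_b),\nabla_ju\ra$, where $a\in1$ and $b\in j-1$. By \eqref{hess},
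\[
u_{b,a}-u_{a,b}=\la T(e_a,e_b),\nabla_ju\ra+O(\e)|\nabla u| .
\]
Thus \eqref{hor} gives
\[
\kappa^{-1}a_j^2\le\int\omega\sum\beta_{ab}\,(u_{b,a}-u_{a,b})+C\e .
\]
We integrate by parts once in each of the two terms. Under either alternative in Definition \ref{D:RT}, both divergences of the tensor $\beta$ are bounded by $C(|D\nabla_ju|+\e|\nabla u|)$. The contributions of $\theta$ and of $\nabla\omega$ are $O(\e)$. It follows that
\begin{equation}\label{tri2}
a_j^2\le C(h_j+\e),\qquad j\ge2 .
\end{equation}
For $j=s$, \eqref{tri1} and \eqref{tri2} give $h_s+a_s\le C\e^{1/4}$. By downward induction they give $h_j+a_j\le C\e^{4^{j-s-1}}$ for all $j\ge2$.
\end{proof}

\begin{theorem}\label{T:sub}
Assume $RT(\kappa,1)$ and $|\nabla\ln\omega|\le\lambda$. For every $f\in C_0^\infty(\bM)$,
\[
\min_u\big(\|\nabla u\|^2+\|f-u\|^2\big)\le C_\lambda\|\nH f\|^2,
\]
where $u$ runs over the Riemannian Sobolev space $W^{1,2}(\omega\mu)$.
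\end{theorem}

\begin{proof}
For $0<\e\le1$ define
\[
E(\e)=\min_u\Big(\sum_j\e^{2j-2}\|\nabla_ju\|^2+\|f-u\|^2\Big).
\]
If $\e\le\e'$, then $E(\e)\le E(\e')\le(\e'/\e)^{2s}E(\e)$. So we may assume that $E>0$, and then $\ln E$ is locally Lipschitz. The choice $u=f$ shows that $E(0^+)\le\|\nH f\|^2$.

Let $\e$ be a point of differentiability, and let $u$ be the minimizer for this value. Using $u$ as a competitor for $\e'>\e$, we find
\begin{equation}\label{Eprime}
\e E'(\e)\le2s\sum_{j\ge2}\e^{2j-2}\|\nabla_ju\|^2 .
\end{equation}
By homogeneity in $f$ we may suppose that $\e^2E(\e)=1$. We now use the metric $g_\e$, which satisfies $RT(\kappa,1/\e)$, and we keep the measure $\omega\mu$. In this metric
\[
|\nabla\ln\omega|\le\lambda\e,\qquad\|\nabla u\|^2+\e^2\|f-u\|^2=1,\qquad\Delta u+\la\nabla\ln\omega,\nabla u\ra=\e^2(u-f).
\]
The last equation is the Euler-Lagrange equation. It shows that $u$ is smooth and that $\|\Delta u\|\le(1+\lambda)\e$. Lemma \ref{L:vertical} applies, and \eqref{Eprime} becomes
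\[
\e E'(\e)\le C_\lambda\e^\gamma E(\e).
\]
Integrating, we obtain $E(1)\le e^{C_\lambda/\gamma}E(0^+)$.
\end{proof}

We write $U(x,r)=\{y:d_r(x,y)<1\}$.

\begin{corollary}
Assume $RT(\kappa,R)$. For $r\le R$, $\lambda\ge0$ and $f\in C_0^\infty(\bM)$,
\begin{equation}\label{tail}
\inf_c\int_{U(x,r)}|f-c|^2\le C_\lambda r^2\int_\bM|\nH f|^2e^{-\lambda d_r(x,\cdot)} .
\end{equation}
If $R\ge1$, then for $0<\tau\le1$ and $f\in W^{1,2}(\bM)$,
\begin{equation}\label{spectral}
\int f\,\big(f-(1-\tau\Delta)^{-1}f\big)\le C\tau^{1/s}\int|\nH f|^2 .
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{tail} we may assume $r=1$. By \cite{GW} there is a smooth function $\varrho$ with $|\varrho-d_g(x,\cdot)|\le1$ and $|\nabla\varrho|\le2$. Apply Theorem \ref{T:sub} with $\omega=e^{-\lambda\varrho}$, and then apply Proposition \ref{P:riemPI} to the minimizer $u$.

The left-hand side of \eqref{spectral} equals $\min_u(\tau\|\nabla u\|_2^2+\|f-u\|_2^2)$. With $r=\tau^{1/2s}$ we have $\tau|\nabla u|^2\le|\nabla u|_{g_r}^2$. It suffices to apply Theorem \ref{T:sub} to $g_r$ with a constant weight, and to use the density of $C_0^\infty(\bM)$.
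\end{proof}

\section{The ball-box theorem and the parabolic Harnack inequality}

From now on we assume $RT(\kappa,R)$.

\begin{theorem}\label{T:ballbox}
For $r\le R$ one has $r\,d_r\le d\le Cr(1+d_r)$ and $\mu(B(x,2r))\le C\mu(B(x,r))$.
\end{theorem}

\begin{proof}
The first inequality is clear from the definition of $g_r$. By Proposition \ref{P:riemPI} and Theorem \ref{T:known}(1), we can fix $\lambda$ such that
\[
\int e^{-\lambda d_r(x,\cdot)}\le C\mu(U(x,r))\qquad\text{for all $x$ and $r\le R$}.
\]
Let $f$ be compactly supported and $1$-Lipschitz for $d$. Then $|\nH f|\le1$ in the weak sense, and \eqref{tail} extends to $f$ by mollification, see \cite{GN}. If $A(x,r)$ denotes the mean of $f$ on $U(x,r)$, we get
\[
\int_{U(x,r)}|f-A(x,r)|^2\le Cr^2\mu(U(x,r)).
\]

Suppose that $d_r(x,y)\le1/2$. Since $2d_r\le d_{r/2}\le2^sd_r$, the set $U(y,r/2)$ is contained in $U(x,r)$, and by the doubling property of $g_r$ it has comparable measure. Hence
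\[
|A(x,r)-A(y,r/2)|\le Cr .
\]
We iterate this with a fixed center. As $f$ is continuous, $|f(x)-A(x,r)|\le Cr$ and $|f(y)-A(y,r/2)|\le Cr$. So $|f(x)-f(y)|\le Cr$. The choice $f=(d(x,y)-d(x,\cdot))^+$ gives $d(x,y)\le Cr$. For general $x$ and $y$, we cut a minimizing geodesic of $g_r$ into pieces of length at most $1/2$.

Finally, $B(x,2r)\subset\{d_r(x,\cdot)<2\}$, while $B(x,r)\supset U(x,r/C)\supset\{d_r(x,\cdot)<C^{-s}\}$. The doubling property follows from that of $g_r$.
\end{proof}

When $R=1$, the choice $r=\min(1,d_g(x,y)^{1/s})$ gives the last assertion in item 1 of Theorem \ref{T:main}. We next remove the tail in \eqref{tail} by an absorption argument, in the manner of \cite{Si}.

\begin{theorem}\label{T:PI}
For $r_0\le R$ and $f\in C^\infty(\bM)$,
\[
\inf_c\int_{B(x_0,r_0/2)}|f-c|^2\le Cr_0^2\int_{B(x_0,r_0)}|\nH f|^2 .
\]
\end{theorem}

\begin{proof}
Set $O(x,r)=\inf_c\int_{B(x,r)}|f-c|^2$. Let $K\ge1$ and $\ell\le R$. We apply \eqref{tail}, with $\lambda=1$, to $\chi(f-c)$. Here $\chi$ equals $1$ on $B(y,K\ell)$, vanishes outside $B(y,2K\ell)$, and has $|\nH\chi|\le1/\ell$. By Theorem \ref{T:ballbox}, $B(y,\ell)\subset U(y,\ell)$, and $d_\ell(y,\cdot)\ge cK-1$ outside $B(y,K\ell)$. Therefore
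\begin{equation}\label{abs1}
O(y,\ell)\le C\ell^2\int_{B(y,2K\ell)}|\nH f|^2+Ce^{-cK}O(y,2K\ell).
\end{equation}

Now let $r\le R$ and $\ell=r/8K$. By doubling, a maximal $\ell/4$-separated subset of $B(x,r)$ has at most $CK^C$ points. Any two of them are joined by a chain of such points with steps smaller than $\ell/2$. Comparing the means of $f$ on the balls of radius $\ell$ along these chains gives
\begin{equation}\label{abs2}
O(x,r)\le CK^C\sup_{y\in B(x,r)}O(y,\ell).
\end{equation}

Let $\Theta<\infty$ be the supremum of $O(x,r)$ over the pairs with $d(x_0,x)+2r\le r_0$. If $(x,r)$ is such a pair and $y\in B(x,r)$, then $(y,r/4)$ is one as well. So \eqref{abs1} and \eqref{abs2} imply
\[
\Theta\le CK^Cr_0^2\int_{B(x_0,r_0)}|\nH f|^2+CK^Ce^{-cK}\Theta .
\]
We conclude by taking $K$ large.
\end{proof}

Theorem \ref{T:known} now applies to $(d,\nH,L)$. This proves items 2 and 3 of Theorem \ref{T:main}, except for the bound on $\nH p$.

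\section{Gradient estimates for the sub-Laplacian}

We first study the operator $\Delta_1$, to which \eqref{Bhor} applies, and then return to $L$. For a vector field $Y$ we set
\[
\cQ(Y)=\int|\DHo Y|^2+\cR_1(Y,Y)+|Y|^2 .
\]

\subsection{An interpolation inequality}

The next lemma is a substitute for Kohn's commutator argument \cite{Ko}. The resolvent of $\Delta$ takes the place of pseudodifferential operators.

\begin{lemma}\label{L:interp}
Assume $RT(\kappa,1)$. For $f\in C_0^\infty(\bM)$ and $N\ge1$,
\[
\|\nabla f\|_2^2\le N\|f\|_2^2+CN^{-1/s}\cQ(\nabla f).
\]
\end{lemma}

\begin{proof}
Let $\cB(u,v)=\int\Delta_1u\,\Delta v$. Inequality \eqref{Bhor}, with $Y=\nabla v$, gives
\[
|\cB(u,v)|\le C\cQ(\nabla u)^{1/2}\cQ(\nabla v)^{1/2},\qquad\cB(u,u)\ge\tfrac12\cQ(\nabla u)-C\|\nabla u\|_2^2 .
\]
By \eqref{CZ}, these inequalities extend from $C_0^\infty(\bM)$ to $\operatorname{Dom}(\Delta)$.

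Let $0<\tau\le1$ and $u=f-(1-\tau\Delta)^{-1}f$. Then
\[
u=-\tau\Delta(f-u),\qquad\|\nabla u\|_2\le\|\nabla f\|_2,\qquad\|u\|_2^2\le\tau\|\nabla f\|_2^2 .
\]
Using \eqref{drift} and Young's inequality, we find
\[
\tfrac12\|\nH u\|_2^2-C\|u\|_2^2\le-\int u\,\Delta_1u=\tau\big(\cB(u,f)-\cB(u,u)\big)\le C\tau\cQ(\nabla f).
\]
Thus $\|\nH u\|_2^2\le C\tau\cQ(\nabla f)$.

Let $\nu$ be the spectral measure of $f$ for $-\Delta$. Applying \eqref{spectral} to $u$ gives
\[
\int\Big(\frac{\tau\lambda}{1+\tau\lambda}\Big)^3d\nu(\lambda)\le C\tau^{1+1/s}\cQ(\nabla f).
\]
Hence $\nu([\lambda,\infty))\le C\lambda^{-1-1/s}\cQ(\nabla f)$ for $\lambda\ge1$. The lemma follows by splitting $\|\nabla f\|_2^2=\int\lambda\,d\nu$ at $\lambda=N$.
\end{proof}

\subsection{Cheng-Yau type estimates}

\begin{proposition}\label{P:full}
If $r_0\le R$ and $\Delta_1u=0$ in $B(x_0,r_0)$, then
\[
|\nabla u|_{g_{r_0}}(x_0)\le C\sup_{B(x_0,r_0)}|u| .
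\]
\end{proposition}

\begin{proof}
We claim that there is $K=K(n,\kappa)\ge1$ with the following property. If $r\le R$ and $\Delta_1u=0$ in $B(x,Kr)$, then for every $\delta>0$
\begin{equation}\label{claim}
|\nabla u|_{g_r}(x)\le\delta\sup_{B(x,Kr)}|\nabla u|_{g_r}+C_\delta\sup_{B(x,Kr)}|u| .
\end{equation}
To prove this we may assume that $r=1$, and that $|\nabla u|\le1$ and $|u|\le\eta\le1$ on $B(x,K)$. Set $V=\mu(B(x,1))$.

We begin with a cutoff function. Let $v=Vk_1$, where $k_t$ is the Riemannian heat kernel with pole $x$. By Proposition \ref{P:riemPI} and the Gaussian bounds,
\[
v\le Ce^{-cd_g(x,\cdot)^2},\qquad v\ge c\ \text{ on }B(x,1),\qquad\|k_{1/2}\|_2^2=k_1(x)\le C/V .
\]
The spectral theorem and \eqref{CZ} then give $\|D\nabla v\|_2^2+\cQ(\nabla v)\le CV$. For a Lipschitz cutoff $0\le\psi\le1$ with $|\nabla\psi|\le1$,
\[
\int\psi^2|\nabla v|^4=-\int v\,\dv(\psi^2|\nabla v|^2\nabla v)\le C\int\psi|\nabla v|^2\big(|D\nabla v|+|\nabla v|\big),
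\]
so that $\int|\nabla v|^4\le CV$. Composing $v$ with a suitable fixed smooth function, we obtain $\chi\in C_0^\infty(\bM)$ with
\[
0\le\chi\le1,\qquad\chi=1\text{ on }B(x,1),\qquad\operatorname{supp}\chi\subset B_g(x,C),\qquad\cQ(\nabla\chi)\le CV .
\]
By Theorem \ref{T:ballbox}, we can choose $K$ such that $B_g(x,C+2)\subset B(x,K)$.

Let $w=|\nabla u|^2$. For $\varphi\ge0$ supported in $B(x,K)$, inequality \eqref{Bhor} with $Y=\varphi\nabla u$ gives
\[
\int\la\nH w,\nH\varphi\ra+\big(|\DHo\nabla u|^2+\cR_1(\nabla u,\nabla u)\big)\varphi\le C\int w\,(\varphi+|\nH\varphi|).
\]
This has two consequences. First, taking for $\varphi$ the square of a cutoff, we see that the integral of $|\DHo\nabla u|^2+\cR_1(\nabla u,\nabla u)$ over the support of $\chi$ is at most $CV$. Since $|u|\le1$ and $|\nabla u|\le1$, it follows that
\[
\cQ(\nabla(\chi u))\le2\cQ(\chi\nabla u)+2\cQ(u\nabla\chi)\le CV .
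\]
Second, $w$ is a subsolution of an equation in divergence form, with principal part $L$ and bounded lower order coefficients. Moser's iteration, based on Theorem \ref{T:known}(2), gives $w(x)^2\le CV^{-1}\int_{B(x,1)}w^2$. As $w\le1$, Lemma \ref{L:interp} applied to $\chi u$ yields
\[
w(x)^2\le CV^{-1}\|\nabla(\chi u)\|_2^2\le C\big(N\eta^2+N^{-1/s}\big),\qquad N\ge1 .
\]
Choosing $N$ large in terms of $\delta$, and using Young's inequality, we obtain \eqref{claim}.

To finish, we may assume that $u$ is smooth on the closure of $B(x_0,r_0)$. Set
\[
r(y)=\frac{r_0-d(x_0,y)}{2K},\qquad\Theta=\sup_{y\in B(x_0,r_0)}|\nabla u|_{g_{r(y)}}(y)<\infty .
\]
If $z\in B(y,Kr(y))$, then $r(z)\ge r(y)/2$, and so $|\nabla u|_{g_{r(y)}}(z)\le2^s\Theta$. With $\delta=2^{-s-1}$, inequality \eqref{claim} gives $\Theta\le\Theta/2+C\sup|u|$.
\end{proof}

The passage to an equation with a right-hand side uses the dyadic comparison of \cite{Wa}.

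\begin{theorem}\label{T:grad}
If $r\le R$ and $u$ is smooth in $B(x,r)$, then
\[
|\nH u|(x)\le\frac Cr\sup_{B(x,r)}|u|+Cr\sup_{B(x,r)}|Lu| .
\]
\end{theorem}

\begin{proof}
Replacing $\bM$ by $\bM\times\R$, we may assume that $\bM$ is not compact. We may also assume that $r\le cR$ with $c$ small, and that $u$ is smooth on the closed ball. By \eqref{drift}, $\Delta_1-L$ is a horizontal vector field of length at most $C/R$.

We first prove the estimate with $\Delta_1$ in place of $L$. Set
\[
F=\sup|\Delta_1u|,\qquad G=r^{-1}\sup|u|+rF,\qquad r_k=2^{-k}r,\qquad B_k=B(x,r_k).
\]
By Theorem \ref{T:known}(2) and the Lax-Milgram theorem, the equation $\Delta_1v_k=\Delta_1u$ has a weak solution in $B_k$ with zero boundary values. Moser's iteration gives $|v_k|\le Cr_k^2F$.

The functions $u_k=u-v_k$ solve $\Delta_1u_k=0$, so they are smooth by H\"ormander's theorem. Proposition \ref{P:full} gives
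\[
|\nH u_0|\le CG\ \text{ on }B_1,\qquad|\nH(u_{k+1}-u_k)|\le Cr_kF\ \text{ on }B_{k+2}.
\]
Hence $|\nH u_k|\le CG$ on $B_{k+1}$ for every $k$. For $y\in B_{k+1}\setminus B_{k+2}$ we get
\[
|u(y)-u(x)|\le CG\,d(x,y)+Cr_k^2F\le CG\,d(x,y).
\]
Therefore $|\nH u|(x)\le CG$.

Now set $r(y)=(r-d(x,y))/2$ and $\Theta=\sup_yr(y)|\nH u|(y)$. The estimate just proved, applied on the balls $B(y,r(y))$, gives
\[
\Theta\le C\big(\sup|u|+r^2\sup|Lu|\big)+C\frac rR\Theta .
\]
The last term is absorbed because $r\le cR$.
\end{proof}

Combined with Theorem \ref{T:known}(3), this proves item 4 of Theorem \ref{T:main}. Applied to $p(\cdot,y,t)$ with $r=\sqrt t$, and combined with Theorem \ref{T:known}(4), it completes the proof of item 3.

\section{A Li-Yau type inequality}

By Theorems \ref{T:known}(3) and \ref{T:grad}, there is $H=H(n,\kappa)\ge1$ such that
\begin{equation}\label{H}
v(x,t-\sigma)+\sqrt\sigma\,|\nH v|(x,t-\sigma)\le Hv(x,t)
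\end{equation}
whenever $\sigma\le R^2$ and $v\ge0$ solves the heat equation on $\bM\times(t-2\sigma,t]$. Nothing else is used in this section. That estimates of this kind imply Li-Yau inequalities is shown in \cite{LYD}. The device of applying Harnack's inequality to auxiliary positive solutions made of time translates goes back to \cite{KT}.

\begin{proposition}
Item 5 of Theorem \ref{T:main} holds.
\end{proposition}

\begin{proof}
Let $u=P_tf+\eta$ with $\eta>0$. For $m$ large we have $\partial_tu\ge-mu$ at all times, since $|\partial_tu|\le\|Lf\|_\infty$.

Suppose that $\partial_tu\ge-mu$ for $t\ge t_1$, and that $\sigma=2\ln(2H)/m$ satisfies $\sigma\le R^2$. We claim that
\[
\partial_tu\ge-\Big(1-\frac1{2H}\Big)mu\qquad\text{for }t\ge t_1+2\sigma .
\]
Indeed, $v=\partial_tu+mu$ is a nonnegative solution for $t\ge t_1$. If the claim fails at $(x,t)$, then $v(x,t)<mu(x,t)/2H$. By \eqref{H}, the function $\phi(\tau)=u(x,t-\tau)$ satisfies on $[0,\sigma]$
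\[
\phi'(\tau)=m\phi(\tau)-v(x,t-\tau)\ge m\phi(\tau)-\tfrac m2\phi(0).
\]
So $\phi$ increases, and $\phi(\sigma)\ge e^{m\sigma/2}\phi(0)=2H\phi(0)$. This contradicts \eqref{H} for $u$.

We iterate the claim. The waiting times form a geometric series, and with $A=8H\ln(2H)$ we obtain
\[
\partial_tu\ge-\frac A{t_0}u\qquad\text{for }t\ge t_0,\quad0<t_0\le R^2 .
\]

Now fix $t\le R^2$ and take $t_0=t/2$. The solution $v=\partial_tu+Au/t_0$ is nonnegative from the time $t_0$ on. For $\tau\le t_0/2$ we write
\[
u(\cdot,t)=u(\cdot,t-\tau)+\int_0^\tau\Big(v-\frac A{t_0}u\Big)(\cdot,t-\sigma)\,d\sigma .
\]
Applying \eqref{H} to $u$ and to $v$, we find at the point $(x,t)$
\[
|\nH u|\le\frac H{\sqrt\tau}\,u+2H\sqrt\tau\,\Big(v+\frac A{t_0}u\Big).
\]
The value $\tau=u/(v+Au/t_0)$ is at most $t_0/A\le t_0/2$. With this choice,
\[
|\nH u|^2\le9H^2u\,\Big(\partial_tu+\frac{4A}tu\Big).
\]
We conclude by letting $\eta\to0$.
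\end{proof}

\section{Liouville and Bonnet-Myers type theorems}

\begin{proposition}
Item 6 of Theorem \ref{T:main} holds.
\end{proposition}

\begin{proof}
It suffices to check the hypotheses of Theorem \ref{T:known} for all radii, and then to apply the Harnack inequality to $u-\inf u$. When $R=\infty$ this has been done.

In the other case we may assume $R=1$, after changing $\kappa$. For $r\ge1$ we have $B(x,r)\subset B_g(x,r)\subset B(x,Cr)$. So doubling follows from the Bishop-Gromov theorem.

For the Poincar\'e inequality we discretize, as in \cite{CS}. Take a maximal $1$-separated set $(x_i)$ for $d_g$, and a partition of unity $(\chi_i)$ subordinate to the balls $B_g(x_i,2)$, with $|\nabla\chi_i|\le C$. Let $f_i$ be the mean of $f$ on $B_g(x_i,2)$, and let $\tilde f=\sum f_i\chi_i$. Items 1 and 2, at the unit scale, give
\[
\int_{B_g(x,r)}|f-\tilde f|^2+|\nabla\tilde f|^2\le C\int_{B(x,Cr)}|\nH f|^2,\qquad r\ge1 .
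\]
It remains to apply Buser's inequality \cite{Bu} to $\tilde f$.
\end{proof}

\begin{proposition}
Item 7 of Theorem \ref{T:main} holds.
\end{proposition}

\begin{proof}
Let $C_0$ be a large constant, and suppose that $\rho R^2\ge C_0$. Passing to $g_r$ with $r=\sqrt{C_0/\rho}$, we may assume that $RT(\kappa,1)$ holds and that $\Ric\ge C_0$ on $\mathcal H$. We claim that $\bM=B_g(x,1)$ for every $x$.

If not, there is a point $z$ with $d_g(x,z)=3/4$. Let $V=\mu(B_g(x,1))$ and $f=(\frac12-d_g(x,\cdot))^+$. Then $f\ge1/4$ on $B_g(x,1/4)$, while $f=0$ on $B_g(z,1/4)$. By doubling,
\[
\inf_{a\in\R}\int_{B_g(x,1)}|f-a|^2\ge cV .
\]
The function $u=e^{t\Delta}f$ satisfies
\[
\|u-f\|_2^2\le tV,\qquad\|\nabla u\|_2^2\le V,\qquad\|\Delta u\|_2^2\le V/t .
\]
For a small fixed $t=t(n,\kappa)$, inequality \eqref{tail} with $\lambda=0$ therefore gives $\|\nH u\|_2^2\ge cV$. But $C_0\|\nH u\|_2^2\le CV$ by \eqref{CZ}. This is impossible if $C_0$ is large, and the claim is proved.

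Theorem \ref{T:ballbox} now gives $\operatorname{diam}(\bM,d)\le C$, and \eqref{tail} bounds the first eigenvalue from below by $c$. Undoing the dilation gives the stated estimates. The same argument shows that the universal cover is compact, so $\pi_1(\bM)$ is finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBG} F. Baudoin, M. Bonnefont, N. Garofalo, \emph{A sub-Riemannian curvature-dimension inequality, volume doubling property and the Poincar\'e inequality}, Math. Ann. 358 (2014).

\bibitem{BBGM} F. Baudoin, M. Bonnefont, N. Garofalo, I. Munive, \emph{Volume and distance comparison theorems for sub-Riemannian manifolds}, J. Funct. Anal. 267 (2014).

\bibitem{BG1} F. Baudoin, N. Garofalo, \emph{Generalized Bochner formulas and Ricci lower bounds for sub-Riemannian manifolds of rank two}, arXiv:0904.1623.

\bibitem{BG2} F. Baudoin, N. Garofalo, \emph{Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries}, J. Eur. Math. Soc. 19 (2017).

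\bibitem{BW} F. Baudoin, J. Wang, \emph{Curvature dimension inequalities and subelliptic heat kernel gradient bounds on contact manifolds}, Potential Anal. 40 (2014).

\bibitem{BY} F. Baudoin, G. Yang, \emph{Sub-Laplacian generalized curvature dimension inequalities on Riemannian foliations}, arXiv:2601.02035.

\bibitem{BBP} M. Bramanti, L. Brandolini, M. Pedroni, \emph{Basic properties of nonsmooth H\"ormander's vector fields and Poincar\'e's inequality}, arXiv:0809.2872.

\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{CaY} H.-D. Cao, S.-T. Yau, \emph{Gradient estimates, Harnack inequalities and estimates for heat kernels of the sum of squares of vector fields}, Math. Z. 211 (1992).

\bibitem{CCL} D.-C. Chang, S.-C. Chang, C. Lin, \emph{On Li-Yau gradient estimate for sum of squares of vector fields up to higher step}, arXiv:1602.01531.

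\bibitem{ChY} S.-Y. Cheng, S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{CS} T. Coulhon, L. Saloff-Coste, \emph{Vari\'et\'es riemanniennes isom\'etriques \`a l'infini}, Rev. Mat. Iberoamericana 11 (1995).

\bibitem{GN} N. Garofalo, D.-M. Nhieu, \emph{Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot-Carath\'eodory spaces}, J. Anal. Math. 74 (1998).

\bibitem{GW} R. Greene, H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem{Gri} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. 182 (1991).

\bibitem{Gro} E. Grong, \emph{Canonical connections on sub-Riemannian manifolds with constant symbol}, arXiv:2010.05366.

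\bibitem{GT} E. Grong, A. Thalmaier, \emph{Curvature-dimension inequalities on sub-Riemannian manifolds obtained from Riemannian foliations, I, II}, Math. Z. 282 (2016).

\bibitem{HS} W. Hebisch, L. Saloff-Coste, \emph{On the relation between elliptic and parabolic Harnack inequalities}, Ann. Inst. Fourier 51 (2001).

\bibitem{Hl} R. Hladky, \emph{Connections and curvature in sub-Riemannian geometry}, arXiv:0912.3535.

\bibitem{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem{Ko} J. J. Kohn, \emph{Pseudo-differential operators and hypoellipticity}, Proc. Sympos. Pure Math. 23 (1973).

\bibitem{KT} A. Kor\'anyi, J. C. Taylor, \emph{Minimal solutions of the heat equation and uniqueness of the positive Cauchy problem on homogeneous spaces}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

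\bibitem{LYD} \emph{Li-Yau inequalities on Dirichlet spaces}, preprint, arXiv:2612.09973.

\bibitem{MM} A. Montanari, D. Morbidelli, \emph{Generalized Jacobi identities and ball-box theorem for horizontally regular vector fields}, arXiv:1201.5209.

\bibitem{Mo} T. Morimoto, \emph{Cartan connection associated with a subriemannian structure}, Differential Geom. Appl. 26 (2008).

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).

\bibitem{SC1} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992).

\bibitem{SC2} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces I, II, III}, J. Reine Angew. Math. 456 (1994); Osaka J. Math. 32 (1995); J. Math. Pures Appl. 75 (1996).

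\bibitem{Wa} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B 27 (2006).

\end{thebibliography}

\end{document}
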